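\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{remark}
\newtheorem{claim}{Claim}[theorem]
\newenvironment{subproof}{\begin{proof}[Proof of Claim]}{\end{proof}}

\newcommand{\had}{\operatorname{had}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\Bx}{\operatorname{Box}}
\newcommand{\Ft}{\mathbb{F}_2}
\newcommand{\A}{\mathcal{A}}
\newcommand{\CL}{\mathsf{C}}

\title{The Definability of Graphs by Counting:\\
No Proper Minor-Closed Class of Patterns Suffices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
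A pattern graph $F$ tells two graphs apart if it has different numbers of
homomorphisms into them. Counting logic with $k$ variables tells apart the
same graphs as the patterns of tree-width less than $k$. The lower bound of
Cai, F\"urer, and Immerman therefore means that patterns of bounded
tree-width cannot define all graphs. Roberson conjectured that the same is
true of every proper minor-closed class of patterns.

We prove this conjecture, with a polynomial bound. For every $h\ge2$ there are
non-isomorphic 6-regular graphs with fewer than $64h^6$ vertices that no
$K_h$-minor-free pattern, of whatever size, tells apart. A polynomial
dependence on $h$ cannot be avoided.

We also strengthen the Cai--F\"urer--Immerman bound. Defining a graph of order
$n$ can require $\Omega(n)$ variables even if the logic has
\begin{itemize}
\item counting quantifiers, and
\item atomic formulas for the homomorphism counts of all rooted patterns
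without a clique minor of order $cn^{1/6}$,
\end{itemize}
where $c>0$ is an absolute constant.

The proof does not use the structure theorem for excluded minors. It combines
a cops-and-robber strategy with the Hopf trace formula.
\end{abstract}

\tableofcontents

\section{Introduction}\label{s:intro}

Every finite graph can be described up to isomorphism, and one would like to
know how complicated the description has to be. For first order sentences
about adjacency and equality, Pikhurko, Veith, and Verbitsky \cite{PVV} proved
that quantifier rank $(n+3)/2$ is enough to tell apart any two non-isomorphic
graphs of order $n$. Counting quantifiers save at most a constant factor in the
worst case. Indeed, Cai, F\"urer, and Immerman \cite{CFI} constructed pairs of
graphs that need $\Omega(n)$ variables in counting logic, or equivalently,
dimension $\Omega(n)$ of the Weisfeiler--Leman algorithm.

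These results can be read as statements about counting. Let $\hom(F,G)$ be the
number of homomorphisms from $F$ to $G$. We call $F$ a \emph{pattern} and say
that it \emph{distinguishes} $G$ and $G'$ if $\hom(F,G)\ne\hom(F,G')$. By a
theorem of Lov\'asz \cite{Lov}, any two non-isomorphic graphs are
distinguished by some pattern. Counting logic with $k$ variables distinguishes
the same pairs as the patterns of tree-width less than $k$ \cite{Dvo,DGR}, and
quantifier rank corresponds in the same way to tree-depth \cite{Gro}. Thus
\cite{PVV} and \cite{CFI} together say that the patterns needed for graphs of
order $n$ have tree-width and tree-depth $\Theta(n)$.

Other classes of patterns go far beyond every finite-variable logic. Planar
patterns, for example, distinguish precisely the graphs that are not quantum
isomorphic, which is an undecidable condition \cite{MRo}. Like the two classes
above, planar graphs are closed under taking minors. There is a reason for
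this: Seppelt \cite{Sep} showed that, if a logic is closed under complementing
the edge relation and its distinguishing power is that of a class of patterns,
then this class can be taken minor-closed. It is therefore natural to ask
whether some proper minor-closed class of patterns defines all graphs. Roberson
\cite{Rob} conjectured that none does. Our main result confirms this.

\begin{theorem}\label{thm:main}
For every $h\ge2$ there are non-isomorphic 6-regular graphs $G$ and $G'$ of the
same order $n<64h^6$ such that
\[
\hom(F,G)=\hom(F,G')
\]
for every graph $F$ without a $K_h$ minor.
\end{theorem}

Let $\had(F)$ denote the \emph{Hadwiger number} of $F$, the order of its
largest clique minor. Let $\eta(n)$ be the least number such that any two
non-isomorphic graphs of order $n$ are distinguished by a pattern $F$ with
$\had(F)\le\eta(n)$. Roberson's conjecture says that $\eta(n)$ is unbounded.
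Theorem~\ref{thm:main} and an old counting argument from the theory of edge
reconstruction give
\begin{equation}\label{eq:eta}
\Bigl\lfloor \tfrac12\, n^{1/6}\Bigr\rfloor\le\eta(n)\le 1+\sqrt{2n\log_2n}
\end{equation}
for all $n\ge2$. So $\eta(n)$ grows polynomially. We do not determine the
exponent.

The proof shows more generally that counts of $K_h$-minor-free patterns do not
determine the count of any pattern with a $K_{4h^3}$ minor
(Corollary~\ref{cor:closure}). Roberson's stronger conjecture in \cite{Rob}
would have $K_h$ in place of $K_{4h^3}$. We prove only this approximate form
of it.

Now we return to logic. Let $\CL^k_h$ be the $k$-variable counting logic with
additional atomic formulas that specify the number of homomorphisms from a
$K_h$-minor-free pattern, where some vertices of the pattern have to be mapped
to the current values of the variables. Neither the size of the patterns nor
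the quantifier rank is restricted. Already for $h=5$ the atoms include all
planar patterns. Nevertheless, the linear lower bound of \cite{CFI} survives.

\begin{theorem}\label{thm:logic}
There is a constant $c>0$ with the following property. For every sufficiently
large $n$ divisible by 8 there are non-isomorphic 6-regular graphs of order $n$
that satisfy the same sentences of $\CL^k_h$ whenever $k\le cn$ and
$2\le h\le cn^{1/6}$.
\end{theorem}

The bound on $k$ is optimal up to the constant, by the theorem of \cite{PVV}.
The bound on $h$ cannot be raised above the right-hand side of
\eqref{eq:eta}, for then a single atom distinguishes any two graphs.

Both theorems rest on the following statement, which mentions neither logic nor
homomorphisms.

\begin{theorem}\label{thm:parity}
Let $h\ge2$ and $t\ge4h^3$. Suppose that the vertex set of a graph $F$ is
partitioned into $V_1,\dots,V_t$ and that each $V_i$ contains a set $O_i$ of
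odd size. Suppose further that, for all $i\ne j$, each component of
$F[V_i\cup V_j]$ contains an even number of vertices of $O_i\cup O_j$. Then
$F$ has a $K_h$ minor.
\end{theorem}

The hypothesis provides a path from $O_i$ to $O_j$ for all $i\ne j$, and paths
for disjoint pairs of indices are disjoint. However, the sets $O_i$ may be
arbitrarily large, and the paths leaving $O_i$ may all start at different
vertices. Only the parity ties them together.

Here is the idea of the proof. Think of $1,\dots,t$ as colors. If $F$ has small
tree-width, a robber living on the set of colors can evade a few cops who sweep
a tree decomposition of $F$, and this contradicts the parity condition. If $F$
only excludes $K_h$, its decomposition has large bags, but a bag consists of at
most $h-1$ trees of shortest routes. We measure the length of a route by the
number of connected pieces with few colors that it is made of. A team of cops
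guards each tree, and its position is described by one number. The positions of
all the cops then form a complex of dimension at most $h$. The robber can
evade the cops continuously over the whole complex, since the colors that
they do not occupy always span a simplex. On the other hand, the sets $O_i$
define a chain map from the simplex of all colors to the complex of positions.
Composing the two maps yields a chain map of a simplex that contradicts the
Lefschetz fixed point theorem.

\subsubsection*{Previous work}

The graphs in Theorems \ref{thm:main} and \ref{thm:logic} come from the
construction of \cite{CFI}, in the form used by F\"urer \cite{Fur}. Roberson
\cite{Rob} expressed their homomorphism counts by systems of linear equations
and characterized the distinguishing patterns by a parity condition, the
existence of a \emph{weak oddomorphism} to the base graph. We use this
reduction and reprove it in Section~\ref{s:hom}. With its help, Roberson showed
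that patterns of bounded degree do not define all graphs, and Neuen \cite{Neu}
showed that patterns of tree-width at most $k$ do not determine the count of
any other pattern.

Roberson's conjecture holds for bounded tree-width by \cite{CFI,Dvo} and for
planar graphs by \cite{MRo}. The closest earlier result that we know of is due
to Neuen and Seppelt \cite{NSe}. They proved the conjecture for the
\emph{vortex-free} classes, which include the graphs of bounded Euler genus.
This leaves out the classes whose description by the graph minor structure
theorem needs vortices, and hence the $K_h$-minor-free graphs for large $h$.
They also showed that the conjecture fails if minors are replaced with
topological minors. Similarly, 2-degenerate patterns define all graphs
\cite{Dvo}, so sparseness alone does not explain Theorem~\ref{thm:main}.
Jim\'enez, Moore, Quiroz, and Yoo \cite{JMQY} proved the analog of the
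conjecture for immersions.

Guarding a shortest path by following the distance of the robber from one of
its ends is an idea of Aigner and Fromme \cite{AFr}. The decomposition in
Section~\ref{ss:domains} is the one that Andreae \cite{And} used to bound the
cop number of graphs with an excluded minor; see also \cite{AGGNT}. We apply it
with a different notion of distance. The topological facts that we need are
classical \cite{Mun}. The upper bound in \eqref{eq:eta} is a version of
M\"uller's argument \cite{Mul}.

\subsubsection*{Organization of the paper}

Section~\ref{s:prel} fixes the terminology and recalls two facts about chain
maps. Theorem~\ref{thm:parity} is proved in Section~\ref{s:parity}.
Section~\ref{s:hom} derives Theorem~\ref{thm:main} and the bounds
\eqref{eq:eta}, and Section~\ref{s:logic} derives Theorem~\ref{thm:logic}.
Some questions are collected in Section~\ref{s:open}.

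\section{Preliminaries}\label{s:prel}

\subsection{Graphs}

Graphs are finite and simple. The subgraph of $F$ induced on a set $X$ is
written $F[X]$. A non-empty set of vertices is \emph{connected} if it induces a
connected subgraph. We identify components with their vertex sets. Two disjoint
sets are \emph{adjacent} if some edge joins them. A graph has a \emph{$K_h$
minor} if it contains $h$ disjoint, connected, pairwise adjacent sets. In a
connected graph such sets can be enlarged so that they partition the vertex
set.

The number $\hom(F,G)$ is the product of the corresponding numbers for the
components of $F$. If $F$ is connected, it is the sum of the corresponding
numbers for the components of $G$.

\subsection{Logic}

\begin{definition}
The formulas of $\CL^k_h$ use at most $k$ variables, which may be requantified.
They are built by Boolean connectives and counting quantifiers
$\exists^{\ge m}x$ from the atoms $x=y$, $E(x,y)$, and
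\[
\hom_{F,w_1,\dots,w_j}(x_1,\dots,x_j)=m.
\]
In the last atom, $F$ is a graph without a $K_h$ minor, $w_1,\dots,w_j$ are
vertices of $F$, and $j,m\ge0$. The atom is true if exactly $m$ homomorphisms
from $F$ to the given graph send each $w_i$ to the value of $x_i$.
\end{definition}

Without the atoms of the last kind this is the counting logic of \cite{CFI}.

\subsection{Chain maps}

A \emph{complex} will be either a finite simplicial complex or a subcomplex of
the product of a tree and a finite cubical grid. All chains have coefficients
in $\Ft$. Thus a $j$-chain is a sum of $j$-dimensional cells, and the boundary
$\partial x$ of a cell $x$ is the sum of its faces of codimension one.

A \emph{chain map} is a linear map on chains that preserves dimension and
commutes with $\partial$. We call it \emph{normalized} if it sends each vertex
to a sum of an odd number of vertices. A composition of normalized chain maps
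is normalized. A complex is \emph{acyclic} if it is non-empty and connected,
and each cycle of positive dimension in it is a boundary. Contractible
complexes are acyclic.

The next two propositions are the acyclic carrier theorem and a special case
of the Hopf trace formula; see \cite{Mun}.

\begin{proposition}\label{prop:carrier}
Let $X$ and $Y$ be complexes. Suppose that each cell $x$ of $X$ is assigned an
acyclic subcomplex $\Gamma(x)$ of $Y$, and that $\Gamma(x')\subseteq\Gamma(x)$
whenever $x'$ is a face of $x$. Then there is a normalized chain map $f$ from
$X$ to $Y$ such that $f(x)$ is a chain in $\Gamma(x)$ for every $x$.
\end{proposition}

\begin{proof}
Send each vertex $x$ to a vertex of $\Gamma(x)$ and continue by induction on
the dimension. For an edge $x$, the chain $f(\partial x)$ is a sum of an even
number of vertices of $\Gamma(x)$. For a cell of higher dimension it is a cycle
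in $\Gamma(x)$. In both cases it is the boundary of a chain in $\Gamma(x)$,
which we take for $f(x)$.
\end{proof}

\begin{proposition}\label{prop:trace}
Let $\Delta$ be the complex of all non-empty subsets of a finite non-empty set,
and let $\Phi$ be a normalized chain map from $\Delta$ to itself. Then some
simplex $\sigma$ occurs in $\Phi(\sigma)$.
\end{proposition}

\begin{proof}
Let $C_j$, $Z_j$, and $B_j$ be the spaces of $j$-chains, $j$-cycles, and
$j$-boundaries, where $Z_0=C_0$ and $B_{-1}=0$. Since $\partial$ identifies
$C_j/Z_j$ with $B_{j-1}$,
\[
\tr(\Phi|C_j)=\tr(\Phi|Z_j)+\tr(\Phi|B_{j-1}).
\]
We have $Z_j=B_j$ for $j>0$. The space $Z_0/B_0$ has dimension one, and $\Phi$
acts on it as the identity because $\Phi$ is normalized. Summing over $j$ in
$\Ft$, we get $\sum_j\tr(\Phi|C_j)=1$. Hence some diagonal entry of $\Phi$ is
non-zero.
\end{proof}

\section{Parity forces a clique minor}\label{s:parity}

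This section is devoted to Theorem~\ref{thm:parity}. We first give a name to
its hypothesis.

\begin{definition}\label{def:marking}
An \emph{odd $t$-marking} of a graph $F$ consists of a partition
$V(F)=V_1\cup\dots\cup V_t$ and sets $O_i\subseteq V_i$ such that
\begin{enumerate}
\item every $O_i$ has odd size;
\item for $i\ne j$, every component of $F[V_i\cup V_j]$ contains an even number
of vertices of $O_i\cup O_j$.
\end{enumerate}
The vertices in $V_i$ are said to have \emph{color} $i$. Adjacent vertices may
have the same color.
\end{definition}

Throughout the section, $h\ge2$, $t\ge4h^3$, and $F$ is a graph with an odd
$t$-marking and without a $K_h$ minor. We will reach a contradiction.

We may assume that $F$ is connected. Indeed, by Condition 2, a component of $F$
meets all the sets $O_i$ with the same parity. By Condition 1 this parity is
odd for some component, and the marking can be restricted to it.

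\subsection{Domains and trunks}\label{ss:domains}

\begin{definition}
A set of vertices is \emph{light} if it is connected and has at most $h+2$
colors.

Let $D$ be a connected set with a root $r\in D$. A \emph{route} of length $m$
to a vertex $v\in D$ is a sequence $J_1,\dots,J_m$ of light subsets of $D$ such
that $r\in J_1$, $v\in J_m$, and any two consecutive sets intersect. The empty
sequence is a route to $r$. The \emph{level} $\ell_D(v)$ is the length of a
shortest route to $v$.
\end{definition}

The two ends of an edge form a light set. Hence every vertex of $D$ has a
level, which is at most $|D|$.

\begin{lemma}\label{lem:levels}
\mbox{}
\begin{enumerate}
\item On a light subset of $D$, any two values of $\ell_D$ differ by at most 1.
\item If $J_1,\dots,J_m$ is a shortest route to some vertex, then each vertex
of $J_i$ has level $i-1$ or $i$.
\end{enumerate}
\end{lemma}

\begin{proof}
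1) A route to one vertex of a light set can be extended by this set to a route
to any other vertex of it.

2) Let $w\in J_i$. Clearly, $\ell_D(w)\le i$. Appending $J_i,\dots,J_m$ to a
shortest route to $w$, we see that $m\le\ell_D(w)+m-i+1$.
\end{proof}

We now construct a rooted tree $T$. Its nodes are connected sets called
\emph{domains}, and each domain $D$ gets a connected subset $S_D$ called its
\emph{trunk}. The root of $T$ is $V(F)$.

Suppose that a domain $D$ has been created, so that its proper ancestors
already have their trunks. Let $\A(D)$ be the set of those proper ancestors $A$
of $D$ for which $S_A$ is adjacent to $D$. Choose any root $r\in D$; this
determines the function $\ell_D$. For each $A\in\A(D)$, choose a vertex of $D$
that has a neighbor in $S_A$, and fix a shortest route to it. The trunk $S_D$
consists of $r$ and all the sets of these routes. The children of $D$ are the
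components of $F[D\setminus S_D]$. We write
\[
\A^+(D)=\A(D)\cup\{D\}.
\]

\begin{lemma}\label{lem:domains}
Every domain $D$ has the following properties.
\begin{enumerate}
\item If $P$ is the parent of $D$, then $\A(D)\subseteq\A^+(P)$.
\item A vertex outside $D$ with a neighbor in $D$ belongs to $S_A$ for some
$A\in\A(D)$.
\item $|\A^+(D)|\le h-1$.
\item For each integer $z$, the vertices $v\in S_D$ with $|\ell_D(v)-z|\le1$
have at most $4h^2$ colors in total.
\end{enumerate}
\end{lemma}

\begin{proof}
1) A trunk that is adjacent to $D$ is either $S_P$, or lies outside $P$ and is
adjacent to $P$.

2) We use induction along $T$. The vertex in question lies either in $S_P$, or
outside $P$. In the latter case it has a neighbor in $P$ and so belongs to the
trunk of an ancestor of $P$.

3) The trunks are disjoint and connected. We claim that the trunks of the
members of $\A^+(D)$ are pairwise adjacent. For two members of $\A(D)$ this
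follows from Item 1 by induction, and $S_D$ is adjacent to each of them by
construction. It remains to recall that $F$ has no $K_h$ minor.

4) By Item 3, the trunk is made of $r$ and at most $h-2$ routes. By
Lemma~\ref{lem:levels}, only the sets $J_{z-1},\dots,J_{z+2}$ of a route can
contain vertices of level $z-1$, $z$, or $z+1$. So the number of colors is at
most $4(h+2)(h-2)+1\le4h^2$.
\end{proof}

Going down the tree, we give each domain $D$ an \emph{index}
$i(D)\in\{1,\dots,h-1\}$ that differs from the indices of all members of
$\A(D)$. This is possible by Item 3. By Item 1 and induction, the members of
each $\A^+(D)$ have pairwise distinct indices.

\subsection{The positions of the cops}

Let $M=|V(F)|$. Subdivide the cube $[0,M]^{h-1}$ into unit cubes and set
\[
Y=T\times[0,M]^{h-1}.
\]
A cell of $Y$ has the form $a\times q$, where $a$ is a node or an edge of $T$
and $q$ is a cell of the cubical grid. Note that
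\begin{equation}\label{eq:dim}
\dim Y\le h.
\end{equation}
We write $e_D$ for the edge of $T$ that joins a domain $D$ to its parent. The
\emph{guards} of a node $D$ are the members of $\A^+(D)$. The guards of an edge
$e_D$ are the members of $\A(D)$. By Item 1 of Lemma~\ref{lem:domains}, a guard
of an edge is also a guard of both its ends.

\begin{definition}\label{def:watched}
A cell $y=a\times q$ of $Y$ \emph{watches} a vertex $v$ of $F$ if, for some
guard $A$ of $a$, we have $v\in S_A$ and
\[
|\ell_A(v)-z_{i(A)}|\le1\quad\text{for all }z\in q.
\]
The set of colors of the vertices watched by $y$ is denoted by $W(y)$.
\end{definition}

\begin{lemma}\label{lem:watched}
If $y'$ is a face of $y$, then $W(y)\subseteq W(y')$. Moreover, $|W(y)|<t$ for
every cell $y$.
\end{lemma}

\begin{proof}
Passing to a face does not remove any guard and does not enlarge $q$. This
gives the inclusion. It is therefore enough to bound $|W(y)|$ for a vertex $y$
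of $Y$. By Items 3 and 4 of Lemma~\ref{lem:domains}, in this case
$|W(y)|\le(h-1)\,4h^2<t$.
\end{proof}

\subsection{Three chain maps}

Let $\Delta$ be the complex of all non-empty sets of colors, and let $\Delta'$
be its subcomplex formed by the sets of at most $h+2$ colors. For a set of
colors $\sigma$, write $V_\sigma=\bigcup_{i\in\sigma}V_i$.

Consider all pairs $(\sigma,K)$ where $\sigma\in\Delta'$ and $K$ is a component
of $F[V_\sigma]$. Each such $K$ is light. We order the pairs by inclusion in
both coordinates. A \emph{flag} is a non-empty sequence
\begin{equation}\label{eq:flag}
\pi=\bigl((\sigma_0,K_0)<(\sigma_1,K_1)<\dots<(\sigma_j,K_j)\bigr),
\end{equation}
and we say that it \emph{ends at} $\sigma_j$. The flags form a simplicial
complex $X$, in which the faces of a flag are its non-empty subsequences. We
will construct normalized chain maps
\[
\Delta'\xrightarrow{\ s\ }X\xrightarrow{\ f\ }Y\xrightarrow{\ g\ }\Delta.
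\]
The first of them is the only place where the sets $O_i$ are used.

\begin{lemma}\label{lem:s}
There is a normalized chain map $s$ from $\Delta'$ to $X$ such that every flag
occurring in $s(\sigma)$ ends at $\sigma$.
\end{lemma}

\begin{proof}
Let $(i_0,\dots,i_j)$ be an ordering of $\sigma$ and let $v\in O_{i_0}$. Define
a flag $\pi(v;i_0,\dots,i_j)$ as in \eqref{eq:flag} by taking
$\sigma_p=\{i_0,\dots,i_p\}$ and letting $K_p$ be the component of
$F[V_{\sigma_p}]$ that contains $v$. Set
\[
s(\sigma)=\sum_{(i_0,\dots,i_j)}\ \sum_{v\in O_{i_0}}\pi(v;i_0,\dots,i_j),
\]
where the outer sum is over all orderings of $\sigma$. For a single color $i$,
the sum has $|O_i|$ terms. Hence $s$ is normalized.

Let $j\ge1$. We compute $\partial s(\sigma)$, grouping the terms according to
the position $p$ of the omitted pair.

If $0<p<j$, then exchanging $i_p$ and $i_{p+1}$ changes neither $v$ nor the
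remaining pairs. So these terms cancel.

If $p=0$, the remaining flag is determined by the set $\{i_0,i_1\}$, the
component $K_1$, and the sequence $(i_2,\dots,i_j)$. It arises once from each
vertex of $K_1\cap O_{i_0}$ and, with $i_0$ and $i_1$ exchanged, once from each
vertex of $K_1\cap O_{i_1}$. By Condition 2 of Definition~\ref{def:marking},
these terms cancel too.

If $p=j$, the terms with a fixed last color $i_j$ add up to
$s(\sigma\setminus\{i_j\})$. Therefore $\partial s(\sigma)=s(\partial\sigma)$.
\end{proof}

The second map lets the cops follow a flag.

\begin{lemma}\label{lem:f}
There is a normalized chain map $f$ from $X$ to $Y$ such that, if a flag $\pi$
ends at $\sigma$ and a cell $y$ occurs in $f(\pi)$, then
$W(y)\cap\sigma\ne\emptyset$.
\end{lemma}

\begin{proof}
For a connected set $K$, let $\dom(K)$ be the smallest domain containing $K$.
The set $K$ meets the trunk of $\dom(K)$, for otherwise it would lie in a child
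of this domain.

Let $\pi$ be a flag as in \eqref{eq:flag}. Put $K=K_j$ and $R=\dom(K)$. Since
$K_0\subseteq K$, the domain $\dom(K_0)$ is $R$ or a descendant of $R$. For
each domain $A\supseteq K_0$, let $J_A$ be the component of $F[K\cap A]$ that
contains $K_0$, and let $I_A$ be the smallest real interval containing
$\ell_A(J_A)$. The set $J_A$ is a light subset of $A$. By
Lemma~\ref{lem:levels},
\begin{equation}\label{eq:interval}
I_A\text{ has integer endpoints and length at most }1.
\end{equation}
For a family $\mathcal B$ of domains containing $K_0$, put
\[
\Bx(\mathcal B)=\bigl\{z\in[0,M]^{h-1}:\ z_{i(A)}\in I_A\text{ for all }
A\in\mathcal B\bigr\}.
\]
If the members of $\mathcal B$ have distinct indices, this is a non-empty
product of intervals and a subcomplex of the grid. Define a subcomplex of $Y$
by
\begin{equation}\label{eq:carrier}
\Gamma(\pi)=\bigl(\{R\}\times\Bx(\A^+(R))\bigr)\ \cup
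\bigcup_{\dom(K_0)\subseteq D\subsetneq R}\bigl(e_D\times\Bx(\A(D))\bigr).
\end{equation}
Here $D$ runs over domains, and each edge $e_D$ is taken together with its
ends. We refer to the first term of \eqref{eq:carrier} as the \emph{top part}
and to the other terms as \emph{edge parts}.

\begin{claim}\label{cl:acyclic}
$\Gamma(\pi)$ is acyclic.
\end{claim}

\begin{subproof}
The parts are arranged in a row along the path from $\dom(K_0)$ to $R$, with
the top part last. Each part is contractible, and two parts that are not
consecutive are disjoint. Two consecutive parts intersect over a single node
$P$, and their intersection is $\{P\}$ times the intersection of two boxes. By
Item 1 of Lemma~\ref{lem:domains}, both boxes contain the non-empty box
$\Bx(\A^+(P))$. So the intersection is convex and non-empty. Adding the parts
one at a time, we see that their union is contractible.
\end{subproof}

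\begin{claim}\label{cl:monotone}
If $\pi'$ is a face of $\pi$, then $\Gamma(\pi')\subseteq\Gamma(\pi)$.
\end{claim}

\begin{subproof}
We mark the objects associated with $\pi'$ by primes. The first and last
components of $\pi'$ satisfy $K_0\subseteq K_0'\subseteq K'\subseteq K$. Hence
\[
\dom(K_0)\subseteq\dom(K_0')\subseteq R'\subseteq R.
\]
For a domain $A\supseteq K_0'$, the set $J_A'$ is a connected subset of
$K\cap A$ containing $K_0$. Therefore $J_A'\subseteq J_A$ and
$I_A'\subseteq I_A$. It follows that each edge part of $\Gamma(\pi')$ lies in
the edge part of $\Gamma(\pi)$ over the same edge. The top part of
$\Gamma(\pi')$ lies in the top part of $\Gamma(\pi)$ if $R'=R$, and in
$e_{R'}\times\Bx(\A(R'))$ otherwise.
\end{subproof}

\begin{claim}\label{cl:caught}
Every cell of $\Gamma(\pi)$ watches a vertex of $K$.
\end{claim}

\begin{subproof}
Consider first a cell $\{R\}\times q$ of the top part. Take $v\in K\cap S_R$.
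Since $J_R=K$, the interval $I_R$ contains $\ell_R(v)$. It also contains
$z_{i(R)}$ for all $z\in q$. As $R$ is a guard of the node $R$, the cell
watches $v$ by \eqref{eq:interval}.

Now consider a cell $a\times q$ of the edge part over $e_D$. Here
$K_0\subseteq D$, but $K\not\subseteq D$. As $K$ is connected, some vertex
$v\in K\setminus D$ has a neighbor in $J_D$. By Item 2 of
Lemma~\ref{lem:domains}, $v\in S_A$ for some $A\in\A(D)$. The set
$J_D\cup\{v\}$ is a connected subset of $K\cap A$ containing $K_0$, so that
$v\in J_A$. Thus $I_A$ contains $\ell_A(v)$, as well as $z_{i(A)}$ for all
$z\in q$. Whether $a$ is $e_D$ or one of its ends, $A$ is a guard of $a$. Again
the cell watches $v$ by \eqref{eq:interval}.
\end{subproof}

By Claims \ref{cl:acyclic} and \ref{cl:monotone},
Proposition~\ref{prop:carrier} gives a normalized chain map $f$ such that
$f(\pi)$ is a chain in $\Gamma(\pi)$. All colors of $K$ belong to $\sigma_j$,
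so Claim~\ref{cl:caught} completes the proof.
\end{proof}

The third map is the strategy of the robber.

\begin{lemma}\label{lem:g}
There is a normalized chain map $g$ from $Y$ to $\Delta$ such that every
simplex occurring in $g(y)$ is disjoint from $W(y)$.
\end{lemma}

\begin{proof}
Assign to a cell $y$ the subcomplex of $\Delta$ formed by the simplices
disjoint from $W(y)$. By Lemma~\ref{lem:watched}, this subcomplex consists of
all faces of a non-empty simplex, and it contains the subcomplexes assigned to
the faces of $y$. Apply Proposition~\ref{prop:carrier}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:parity}]
The composition $\Phi=g\circ f\circ s$ is a normalized chain map from $\Delta'$
to $\Delta$. A simplex with $h+2$ colors has dimension $h+1$, and by
\eqref{eq:dim} there are no cells of this dimension in $Y$. Hence $\Phi$
vanishes on all such simplices. Extend $\Phi$ to $\Delta$ by setting
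$\Phi(\sigma)=0$ for $|\sigma|>h+2$. For these $\sigma$ we have
$\partial\Phi(\sigma)=0=\Phi(\partial\sigma)$, so the extension is again a
normalized chain map.

By Proposition~\ref{prop:trace}, some $\sigma$ occurs in $\Phi(\sigma)$. Then
there are a flag $\pi$ occurring in $s(\sigma)$ and a cell $y$ occurring in
$f(\pi)$ such that $\sigma$ occurs in $g(y)$. By Lemma~\ref{lem:s}, the flag
$\pi$ ends at $\sigma$. By Lemma~\ref{lem:f}, $\sigma$ meets $W(y)$. By
Lemma~\ref{lem:g}, it does not. This contradiction proves the theorem.
\end{proof}

\section{Distinguishing graphs by homomorphism counts}\label{s:hom}

\subsection{The construction}

Let $B$ be a connected graph with at least two vertices, called the
\emph{base}. Write $E(b)$ for the set of edges at a vertex $b$.

\begin{definition}[\cite{CFI,Fur,Rob}]
Let $U\subseteq V(B)$, and let $\chi_U$ be its indicator function with values
in $\Ft$. The vertices of the graph $B_U$ are the pairs $(b,x)$ such that
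\[
b\in V(B),\qquad x\colon E(b)\to\Ft,\qquad \sum_{e\in E(b)}x(e)=\chi_U(b).
\]
Vertices $(b,x)$ and $(b',x')$ are adjacent if $bb'$ is an edge of $B$ and
$x(bb')=x'(bb')$. The vertices with first coordinate $b$ form the \emph{fiber}
over $b$. We write $B_0$ for $B_\emptyset$ and $B_b$ for $B_{\{b\}}$.
\end{definition}

If $B$ is cubic, then $B_U$ is 6-regular and has $4|V(B)|$ vertices.

Projection to the first coordinate is a homomorphism from $B_U$ to $B$. Fix a
homomorphism $\phi\colon F\to B$. The homomorphisms from $F$ to $B_U$ that
project to $\phi$ are in one-to-one correspondence with the solutions of the
following linear system $L(\phi,U)$ over $\Ft$. It has an unknown $x_{v,e}$ for
each $v\in V(F)$ and each $e\in E(\phi(v))$, and its equations are
\begin{align}
\sum_{e\in E(\phi(v))}x_{v,e}&=\chi_U(\phi(v))
&&\text{for each vertex $v$ of $F$},\label{eq:vertex}\\
x_{v,e}+x_{w,e}&=0
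&&\text{for each edge $vw$ of $F$, where $e=\phi(v)\phi(w)$}.\label{eq:edge}
\end{align}

\begin{lemma}[Roberson \cite{Rob}]\label{lem:count}
Let $b\in V(B)$.
\begin{enumerate}
\item For every $F$ we have $\hom(F,B_0)\ge\hom(F,B_b)$, with equality if and
only if $L(\phi,\{b\})$ is solvable for every homomorphism $\phi\colon F\to B$.
\item $\hom(B,B_0)>\hom(B,B_b)$. In particular, $B_0$ and $B_b$ are not
isomorphic.
\end{enumerate}
\end{lemma}

\begin{proof}
1) The system $L(\phi,\emptyset)$ is the homogeneous version of
$L(\phi,\{b\})$. So it has at least one solution, and the number of solutions
of $L(\phi,\{b\})$ is either the same or zero.

2) Let $\phi$ be the identity map of $B$. Adding up all equations of
$L(\phi,\{b\})$ gives $0=1$.
\end{proof}

\subsection{Patterns with an excluded minor}

\begin{lemma}\label{lem:solvable}
Let $h\ge2$ and $t=4h^3$. Suppose that the base $B$ has a $K_t$ minor and that
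$F$ has no $K_h$ minor. Then $L(\phi,\{b\})$ is solvable for every homomorphism
$\phi\colon F\to B$ and every $b\in V(B)$.
\end{lemma}

\begin{proof}
Assume the opposite. Then some equations of the system add up to $0=1$. Let
$O\subseteq V(F)$ and $E'\subseteq E(F)$ index the equations of the form
\eqref{eq:vertex} and \eqref{eq:edge}, respectively, that occur in this sum.
For $a\in V(B)$, put $O(a)=O\cap\phi^{-1}(a)$. The right-hand sides show that
$|O(b)|$ is odd.

For an edge $e=aa'$ of $B$, let $F_e$ be the bipartite graph between
$\phi^{-1}(a)$ and $\phi^{-1}(a')$ formed by the edges of $E'$ that are mapped
to $e$. Since each unknown $x_{v,e}$ cancels in the sum, the vertices of odd
degree in $F_e$ are exactly those of $O(a)\cup O(a')$. Suppose that a set
$K\subseteq V(F)$ contains either both ends or no end of each edge of $F_e$.
Counting the edges of $F_e$ inside $K$ from both sides, we get
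\begin{equation}\label{eq:congr}
|K\cap O(a)|\equiv|K\cap O(a')|\pmod 2.
\end{equation}
Taking $K=V(F)$ and using the connectivity of $B$, we conclude that $|O(a)|$ is
odd for all $a$.

Partition $V(B)$ into connected, pairwise adjacent sets $Q_1,\dots,Q_t$, and
choose a vertex $a_i$ in each $Q_i$. Set
\[
V_i=\phi^{-1}(Q_i),\qquad O_i=O(a_i).
\]
Let $i\ne j$, and let $K$ be a component of $F[V_i\cup V_j]$. Then
\eqref{eq:congr} applies to every edge of $B[Q_i\cup Q_j]$. This graph contains
a path from $a_i$ to $a_j$, and hence $|K\cap O_i|\equiv|K\cap O_j|\pmod 2$.
We have found an odd $t$-marking of $F$, contrary to Theorem~\ref{thm:parity}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $t=4h^3$. Replace each vertex of $K_t$ with a cycle of length $t-1$, and
attach the $t-1$ edges at this vertex to distinct vertices of the cycle. The
result is a connected cubic graph $B$ of order $t(t-1)$ with a $K_t$ minor.
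Take $G=B_0$ and $G'=B_b$ for any $b\in V(B)$. These graphs are 6-regular and
have $4t(t-1)<64h^6$ vertices. They are non-isomorphic by
Lemma~\ref{lem:count}. By Lemmas \ref{lem:count} and \ref{lem:solvable}, no
$K_h$-minor-free pattern distinguishes them.
\end{proof}

\begin{corollary}\label{cor:closure}
Let $h\ge2$, and let $H$ be any graph with a $K_{4h^3}$ minor. Then there are
two graphs that are distinguished by $H$ but by no pattern without a $K_h$
minor.
\end{corollary}

\begin{proof}
Let $B$ be a component of $H$ that has a $K_{4h^3}$ minor, and let
$b\in V(B)$. Let $G$ be the disjoint union of $B_0$ and $H$, and let $G'$ be
the disjoint union of $B_b$ and $H$. By Lemmas \ref{lem:count} and
\ref{lem:solvable}, no connected $K_h$-minor-free pattern distinguishes $G$ and
$G'$. Hence no disconnected one does. For each component $C$ of $H$ we have
$\hom(C,G)\ge\hom(C,G')>0$, and the first inequality is strict for $C=B$.
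Therefore $\hom(H,G)>\hom(H,G')$.
\end{proof}

\begin{remark}
In the terminology of \cite{Rob}, the homomorphism distinguishing closure of
the $K_h$-minor-free graphs consists of $K_{4h^3}$-minor-free graphs. Also, a
graph that has a weak oddomorphism to $K_{4h^3}$ has a $K_h$ minor.
\end{remark}

\subsection{The order of magnitude}

\begin{proposition}\label{prop:eta}
The bounds \eqref{eq:eta} hold for every $n\ge2$.
\end{proposition}

\begin{proof}
Let $h=\lfloor n^{1/6}/2\rfloor$. If $h\le1$, the lower bound is trivial.
Otherwise add isolated vertices to the two graphs of Theorem~\ref{thm:main}
until they have order $n$. They remain non-isomorphic, and each pattern that
distinguishes them has a $K_h$ minor.

For the upper bound we follow \cite{Mul}. Let $G$ and $G'$ be non-isomorphic
graphs on $\{1,\dots,n\}$, and consider the family of all graphs on this set
that are isomorphic to one of them. It has at most $2\,n!$ members. As long as
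the family has more than one member, pick a pair of vertices that is adjacent
in some but not all of them. This splits the family in two, and we keep a part
of at most half the size. After $m\le1+\log_2n!\le n\log_2n$ steps a single
graph remains, say a copy of $G$.

We thus have adjacency conditions on $m$ pairs that are met by some relabeling
of $G$ and by no relabeling of $G'$. By inclusion and exclusion, the number of
relabelings of a graph that meet these conditions is a fixed linear combination
of the numbers of injective homomorphisms from patterns with at most $m$ edges.
By M\"obius inversion, each of the latter numbers is a linear combination of
homomorphism counts of quotients of the pattern, which have at most $m$ edges
too. Therefore some $F$ with at most $m$ edges distinguishes $G$ and $G'$. It
satisfies $\binom{\had(F)}{2}\le m$, and so $\had(F)\le1+\sqrt{2m}$.
\end{proof}

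\section{The number of variables}\label{s:logic}

To prove Theorem~\ref{thm:logic}, we need a base that keeps a large clique
minor after the removal of linearly many vertices. A \emph{separator} of a
graph of order $N$ is a set of vertices whose removal leaves only components
with at most $2N/3$ vertices. We use two known facts.

\begin{proposition}\label{prop:sep}
\mbox{}
\begin{enumerate}
\item {\rm(Bollob\'as \cite{Bol})} There is $\varepsilon>0$ such that, for
every sufficiently large even $N$, some connected cubic graph of order $N$ has
no separator with fewer than $\varepsilon N$ vertices.
\item {\rm(Kawarabayashi and Reed \cite{KRe}; see also \cite{Kri})} For every
$\varepsilon>0$ there is $\delta>0$ such that every graph of order $N$ without
a separator of fewer than $\varepsilon N$ vertices has a clique minor of order
at least $\delta\sqrt N$.
\end{enumerate}
\end{proposition}

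Item 1 holds because a random cubic graph is an expander with probability
tending to 1.

Fix $\varepsilon$ and a graph $B$ of order $N$ as in Item 1. If
$S\subseteq V(B)$ and $|S|\le\varepsilon N/2$, then $B-S$ has a component with
more than $2N/3$ vertices. We denote it by $\beta(S)$. Note that
$\beta(S')\subseteq\beta(S)$ whenever $S\subseteq S'$ and both are defined. A
separator of $B[\beta(S)]$ together with $S$ is a separator of $B$, so that it
has at least $\varepsilon N/2$ vertices. By Item 2, there is therefore an
absolute constant $\gamma>0$ such that every $B[\beta(S)]$ has a clique minor
of order at least $\gamma\sqrt N$.

In the rest of the section we assume that
\begin{equation}\label{eq:kh}
k\le\varepsilon N/2,\qquad h\ge2,\qquad 4h^3\le\gamma\sqrt N.
\end{equation}
Fix a vertex $b^*$ of $B$, and let $G=B_0$ and $G'=B_{b^*}$.

\begin{definition}
Let $\alpha$ and $\alpha'$ be assignments of vertices of $G$ and $G'$,
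respectively, to the same set of at most $k$ variables. Let $S\subseteq V(B)$
be the projection of the set of values of $\alpha$. We call $\alpha$ and
$\alpha'$ \emph{matched} if there are a vertex $b\in\beta(S)$ and an
isomorphism $\psi$ from $G'$ to $B_b$ such that $\psi$ preserves first
coordinates and $\psi\circ\alpha'=\alpha$.
\end{definition}

The last equality makes sense because $b\notin S$, and the graphs $B_0$ and
$B_b$ have the same fibers over all vertices other than $b$. Restrictions of
matched assignments to fewer variables are matched.

\begin{lemma}\label{lem:matched}
Matched assignments satisfy the same formulas of $\CL^k_h$ in $G$ and in $G'$.
\end{lemma}

\begin{proof}
We use induction on the formula. Let $S$, $b$, and $\psi$ be as in the
definition. Since $\psi$ is an isomorphism, for an atomic formula it suffices
to compare its truth values in $B_0$ and in $B_b$ under the same assignment
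$\alpha$. For equality and adjacency they obviously agree.

\begin{claim}
Every atom $\hom_{F,w_1,\dots,w_j}(x_1,\dots,x_j)=m$ has the same truth value
under $\alpha$ in $B_0$ and in $B_b$.
\end{claim}

\begin{subproof}
Each homomorphism counted by the atom projects to a homomorphism
$\phi\colon F\to B$ with $\phi(w_1),\dots,\phi(w_j)\in S$. Fix such a $\phi$.
Apply Lemma~\ref{lem:solvable} to the base $B[\beta(S)]$ and to the restriction
of $\phi$ to the subgraph of $F$ induced on $\phi^{-1}(\beta(S))$. This is
allowed by \eqref{eq:kh}. Extend the resulting solution by giving all other
unknowns of $L(\phi,\{b\})$ the value 0. The new unknowns are precisely those
$x_{v,e}$ for which $e$ has an end outside $\beta(S)$. Hence the extension
solves $L(\phi,\{b\})$, and it vanishes on all unknowns $x_{w_i,e}$.

Adding this solution is a bijection from the solutions of $L(\phi,\emptyset)$
to the solutions of $L(\phi,\{b\})$ that does not change the images of
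$w_1,\dots,w_j$. Summing over $\phi$, we see that the two counts are equal.
\end{subproof}

Boolean connectives cause no difficulty. It remains to consider a formula
$\exists^{\ge m}x\,\Psi$, for which we use the argument of \cite{CFI}.
Restricting the assignments to its free variables, we may assume that they are
defined on at most $k-1$ variables, not including $x$.

Let $a\in V(B)$. Choose $b'\in\beta(S\cup\{a\})$ and a path $P$ from $b$ to
$b'$ inside $\beta(S)$. For each vertex $(u,y)$ of $B_b$, add 1 to $y(e)$ for
all edges $e\in E(u)$ that lie on $P$. This defines an isomorphism from $B_b$
to $B_{b'}$ that is the identity on the fibers over $S$. Let $\psi_a$ be its
composition with $\psi$. As $b'\ne a$, the map $\psi_a$ takes the fiber of $G'$
over $a$ bijectively to the fiber of $G$ over $a$. For every vertex $v'$ of the
former fiber, the assignments
\[
\alpha\cup\{x\mapsto\psi_a(v')\}\quad\text{and}\quad\alpha'\cup\{x\mapsto v'\}
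\]
are matched, as witnessed by $b'$ and $\psi_a$.

Doing this for all $a$, we obtain a bijection from $V(G')$ to $V(G)$. By the
induction hypothesis it preserves the truth of $\Psi$. So $\Psi$ holds for
equally many values of $x$ in both graphs.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:logic}]
Let $n=4N$, where $N$ is even and sufficiently large. If $c$ is small enough,
then $k\le cn$ and $2\le h\le cn^{1/6}$ imply \eqref{eq:kh}. The graphs $G$ and
$G'$ are 6-regular, have order $n$, and are non-isomorphic by
Lemma~\ref{lem:count}. The empty assignments are matched, with $b=b^*$ and
$\psi$ the identity. By Lemma~\ref{lem:matched}, $G$ and $G'$ satisfy the same
sentences of $\CL^k_h$.
\end{proof}

\section{Open questions}\label{s:open}

\begin{enumerate}
\item What is the exponent of $\eta(n)$? By \eqref{eq:eta}, it lies between
$1/6$ and $1/2$.

\item Does Theorem~\ref{thm:parity} hold with $t=O(h)$? This would give graphs
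of order $O(h^2)$ in Theorem~\ref{thm:main} and would determine $\eta(n)$ up to
a factor of $O(\sqrt{\log n})$. In our proof, one factor of $h$ comes from the
number of guards, one from the number of routes in a trunk, and one from the
dimension of $Y$.

\item Does Theorem~\ref{thm:main} extend to the patterns that exclude a fixed
graph as an induced minor? The exclusion of $K_h$ is used only in Item 3 of
Lemma~\ref{lem:domains}, but this item fails for induced minors.

\item For planar patterns it is undecidable whether two given graphs can be
distinguished \cite{MRo}. Is the same true for $K_h$-minor-free patterns for
each $h\ge5$? Theorem~\ref{thm:main} rules out the possibility that, for large
$h$, the problem is just graph isomorphism.

\item For fixed $h$, the worst case number of variables for graphs of order $n$
is $\Theta(n)$ both in counting logic and in its extension by
$K_h$-minor-free patterns. Are the two leading constants the same?
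\end{enumerate}

\end{document}
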